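\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}

\newcommand{\rG}{\mathrm{G}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\rl}{\mathbb{R}}
\newcommand{\cx}{\mathbb{C}}
\newcommand{\qt}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\hn}{\widehat{\nabla}}
\newcommand{\Db}{\overline{D}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Mtheorem}{Main Theorem}
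\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Local minima of the Yang--Mills--Higgs energy on $\rl^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every compact structure group, we prove that a finite energy local minimizer of the Yang--Mills--Higgs energy on $\rl^3$, without Higgs potential, is a global minimizer. We also classify the minimizers: they are sums of a monopole and an antimonopole supported on orthogonal parts of the Dynkin diagram. For a simple group, all local minimizers solve a Bogomolny equation if and only if the rank is at most two.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background}

Let $\rG$ be a compact, connected Lie group, and fix an invariant inner product on its Lie algebra $\g$. A \emph{configuration} is a pair $(A,\Phi)$, where $\nabla=\rd+A$ is a smooth connection on the trivial $\rG$-bundle over $\rl^3$ and $\Phi\colon\rl^3\to\g$ is a smooth \emph{Higgs field}. With $B=\ast F_A$, its \emph{Yang--Mills--Higgs energy} is
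\begin{equation}\label{eq:energy}
	\cE(A,\Phi)=\int_{\rl^3}\left(|B|^2+|\nabla\Phi|^2\right).
\end{equation}
Finite energy solutions of the Bogomolny equations $B=\nabla\Phi$ and $B=-\nabla\Phi$ are called \emph{monopoles} and \emph{antimonopoles}, respectively. The standard reference is \cite{JT80}.

\begin{definition}[Minimizers]\label{def:min}
A finite energy configuration is a \emph{global minimizer} if
\begin{equation}\label{eq:min}
	\cE(A+a,\Phi+\varphi)\geqslant\cE(A,\Phi)
\end{equation}
for all smooth, compactly supported $(a,\varphi)$. It is a \emph{local minimizer} if there are $m\geqslant1$ and $\varepsilon>0$ such that \eqref{eq:min} holds whenever, in addition, $\sum_{n\leqslant m}\|\nabla^n(a,\varphi)\|_{L^2}<\varepsilon$.
\end{definition}

Monopoles and antimonopoles are global minimizers. The converse problem is to find all local minimizers, and in particular to decide whether there are \emph{metastable} ones, that is, local minimizers which are not global.

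For $\rG=\SU(2)$ this was settled by Taubes. There are critical points which solve neither Bogomolny equation \cite{T82}, but the Hessian has negative directions at each of them \cite{T83}. Critical points of this kind are also known for $\SU(N)$; see \cite{IS99}. The corresponding problem for Yang--Mills connections on homogeneous 4-manifolds was studied by Bourguignon and Lawson \cite{BL81} for groups of low rank. For arbitrary groups, Stern \cite{S10} proved that a local minimizer splits into a self-dual and an anti-self-dual part which commute with each other. For recent work on the abelian Higgs model, see \cite{B26}. To our knowledge, the problem for \eqref{eq:energy} has remained open for general $\rG$.

Stern's argument carries over to \eqref{eq:energy}, but it does not solve the problem. A monopole and an antimonopole with values in commuting subalgebras always add up to a critical point, and one still has to decide which of these sums are local minimizers. Some are and some are not. Taubes' method finds negative directions when a certain Dirac operator has nonzero index, but the two summands contribute to this index with opposite signs, and their contributions can cancel.

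\smallskip

The answer is stated in terms of roots. Fix a Cartan subalgebra $\ft\subset\g$ and a set of simple roots. We regard roots as real linear forms, so that $t\in\ft$ acts on the root space $\g_\alpha\subset\g_\cx$ by $\ri\alpha(t)$. Let $J^+$ and $J^-$ be \emph{orthogonal} sets of simple roots. This means that they are disjoint, and that no edge of the Dynkin diagram joins them. Either set may be empty. They determine commuting semisimple subalgebras $\fl^\pm\subset\g$. Let $\fz\subset\ft$ be the common kernel of the roots in $J^+\cup J^-$, and let $\fn\subset\g_\cx$ be the sum of the $\g_\alpha$ over the positive roots outside the span of $J^+\cup J^-$.

\begin{definition}[Separated configurations]\label{def:sep}
A configuration is \emph{separated} if, for some orthogonal $J^\pm$, it is gauge equivalent to
\[
	(A,\Phi)=(A^++A^-,\ \Phi^++\Phi^-+z),
\]
where $(A^+,\Phi^+)$ is an $\fl^+$-valued monopole, $(A^-,\Phi^-)$ is an $\fl^-$-valued antimonopole, $z\in\fz$ is constant, and $-\ri\ad\Phi$ is positive semidefinite on $\fn$ at every point.
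\end{definition}

\begin{remark}
Monopoles are separated, with $J^+$ the set of all simple roots. An $\SU(N)$-configuration is separated exactly when it is a direct sum of blocks, each a monopole or an antimonopole, ordered so that the eigenvalues of $-\ri\Phi$ on each block are at least as large as those on the next.
\end{remark}

\subsection*{Main results}

Our main theorem solves the problem for all groups. Apart from finite energy, nothing is assumed about the behavior at infinity. In particular, the symmetry breaking is arbitrary.

\begin{Mtheorem}\label{thm:main}
Let $\rG$ be a compact, connected Lie group. For a finite energy configuration $(A,\Phi)$ on $\rl^3$ the following are equivalent:
\begin{enumerate}
	\item $(A,\Phi)$ is a local minimizer.
	\item $(A,\Phi)$ is a global minimizer.
	\item $(A,\Phi)$ is separated.
\end{enumerate}
\end{Mtheorem}

For example, place a nontrivial $\SU(2)$-monopole and a nontrivial $\SU(2)$-antimonopole in the two diagonal blocks of $\SU(4)$. Add a constant to the Higgs field, so that the eigenvalues of $-\ri\Phi$ at infinity are $\mu\pm m_1$ and $-\mu\pm m_2$, with $m_1,m_2>0$. This critical point is a local minimizer if and only if $2|\mu|\geqslant m_1+m_2$, whatever the charges and positions of the two summands are.

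\begin{corollary}\label{cor:rank}
Let $\rG$ be simple. Every local minimizer is a monopole or an antimonopole if and only if $\rG$ has rank at most two, that is, $\g$ is $\mathfrak{su}(2)$, $\mathfrak{su}(3)$, $\mathfrak{sp}(2)$, or $\g_2$.
\end{corollary}

The main step of the proof turns the positivity of the second variation into a \emph{pointwise} inequality, Proposition~\ref{prop:pointwise}. It bounds $B$ by the square of $\Phi$ on each summand of $\g_\cx$ on which both the monopole and the antimonopole act. To prove it, we reverse the sign of the Higgs field of the antimonopole. This gives an instanton on $\rl^4$, and we build test fields from its Green's function.

Taubes' theorem for $\SU(2)$ only assumes that the Hessian is nonnegative. We use local minimality in Proposition~\ref{prop:split}, and we do not know whether a nonnegative Hessian suffices for general $\rG$.

\subsection*{Organization of the paper}
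Section~\ref{sec:split} adapts Stern's splitting theorem to \eqref{eq:energy} and recalls the asymptotics of monopoles. Section~\ref{sec:second} is about the second variation and its zero modes. In Section~\ref{sec:instanton} we introduce the auxiliary instanton and prove a Liouville theorem for it. In Section~\ref{sec:pointwise} we prove the pointwise inequality and derive a sign condition on the Higgs field. Main Theorem~\ref{thm:main} and Corollary~\ref{cor:rank} are proved in Section~\ref{sec:proofs}.

\section{The splitting of a local minimizer}\label{sec:split}

We write $y$ for points of $\rl^3$ and $r=|y|$. Greek indices run from $0$ to $3$. In a formula with the three indices $i,j,k$, the triple $(i,j,k)$ is a cyclic permutation of $(1,2,3)$.

A configuration defines an $x_0$-invariant connection $\widehat A=\Phi\,\rd x_0+A$ on $\rl^4=\rl\times\rl^3$, with covariant derivative $\hn$ and curvature $F$. We orient $\rl^4$ so that monopoles are self-dual. Then $F=F^++F^-$, where
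\[
	F^\pm_{jk}=\pm F^\pm_{i0}=M_i^\pm\coloneqq\tfrac12(B_i\pm\nabla_i\Phi).
\]
Invariant quantities are integrated over $\rl^3$. Since $\langle B,\nabla\Phi\rangle$ is a divergence, the differences $\cE-2\|F^\pm\|_{L^2}^2$ are unchanged by compactly supported perturbations.

Let $(A,\Phi)$ be a finite energy critical point. Then $\widehat A$ is a Yang--Mills connection, so $F^\pm$ are closed and coclosed, and $\widehat A$ is real analytic in local Coulomb gauges \cite[Chapter~V]{JT80}. A ball of radius $\rho$ in $\rl^4$ has energy at most $2\rho\,\cE(A,\Phi)$. Hence Uhlenbeck's small energy estimate \cite{U82} and elliptic regularity give
\begin{equation}\label{eq:reg}
	|\hn^nF|(y)\leqslant C_n\|F\|_{L^2(\{|y'-y|<1\})},\qquad n\geqslant0.
\end{equation}
Thus $\hn^nF\in L^2\cap L^\infty$. The function $|\Phi|$ is Lipschitz and has gradient in $L^2$. It therefore differs from a constant by an $L^6$ function, and is bounded. It follows by approximation that perturbations with all derivatives in $L^2$ may be used in place of compactly supported ones, both here and in Definition~\ref{def:min}.

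For a unit vector $X\in\rl^4$, let $\tau_s$ be the pullback by $x\mapsto x+sX$, combined with parallel transport. Thus $\partial_s\tau_s=\tau_s\hn_X$. Following \cite{S10}, put
\[
	a_s=\int_0^s\tau_\sigma\,\iota_XF^+\,\rd\sigma .
\]
This 1-form is $x_0$-invariant. The commutator $[\hn,\tau_s]$ is an integral of the curvature, so \eqref{eq:reg} shows that every Sobolev norm of $a_s$ is $O(s)$.

The next proposition and its proof are Stern's \cite[Section~3]{S10}, transferred to $x_0$-invariant connections. His theorem does not apply as stated, so we include the argument.

\begin{proposition}\label{prop:split}
Let $(A,\Phi)$ be a local minimizer, in a radial gauge on $\rl^3$. There are commuting semisimple subalgebras $\fh^\pm\subset\g$ with the following properties.
\begin{enumerate}
	\item[(a)] $A=A^++A^-$ and $\Phi=\Phi^++\Phi^-+\Phi^0$. Here $(A^+,\Phi^+)$ is an $\fh^+$-valued monopole, $(A^-,\Phi^-)$ is an $\fh^-$-valued antimonopole, and $\Phi^0$ is a constant commuting with $\fh^\pm$.
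	\item[(b)] At every point, $\fh^\pm$ is generated by the components of $\hn_X^nF^\pm$, for $n\geqslant0$ and $|X|=1$.
	\item[(c)] For small $s$, the configuration $\widehat A+a_s$ is a critical point with nonnegative second variation, and its self-dual curvature is $\tau_sF^+$.
\end{enumerate}
\end{proposition}

\begin{proof}
In a gauge with $\widehat A(X)=0$ we have $\widehat A+a_s=\tau_s\widehat A-\int_0^s\tau_\sigma\iota_XF^-\rd\sigma$. We differentiate the curvature in $s$ and use $\rd_{\widehat A}\iota_XF^+=\hn_XF^+$. This gives
\begin{equation}\label{eq:Fs}
	F_{\widehat A+a_s}=F^-+\tau_sF^+-C_s,\qquad
	C_s=\iint_{0<\sigma<\sigma'<s}[\tau_\sigma\iota_XF^-\wedge\tau_{\sigma'}\iota_XF^+]\,\rd\sigma\,\rd\sigma'.
\end{equation}
We prove by induction on $N\geqslant0$ that
\begin{equation}\label{eq:AN}
	[\hn^lF^+,\hn^nF^-]=0\quad\text{in all components, whenever }l+n<N.
\end{equation}
There is nothing to prove for $N=0$. Assume \eqref{eq:AN}, and set
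\[
	K_{\mu_1\dots\mu_N\alpha\beta}
	=\sum_\rho[\hn_{\mu_1}\cdots\hn_{\mu_N}F^+_{\alpha\rho},F^-_{\beta\rho}]
	=(-1)^N\sum_\rho[F^+_{\alpha\rho},\hn_{\mu_1}\cdots\hn_{\mu_N}F^-_{\beta\rho}].
\]
By \eqref{eq:AN} and the Jacobi identity, the order of the derivatives does not matter here. The second equality follows by differentiating \eqref{eq:AN}. Contraction identifies $\Lambda^+\otimes\Lambda^-$ with the traceless symmetric 2-tensors, so the inductive step amounts to $K=0$.

In spinor notation, the field equation for $F^+$ makes the first expression for $K$ symmetric in its $N+2$ positive spinor indices. The equation for $F^-$ makes the second one symmetric in the negative indices. Therefore $K$ is a totally symmetric, traceless tensor.

By \eqref{eq:AN}, we have $\|C_s\|_{L^2}=O(s^{N+2})$. To expand $\langle F^-,C_s\rangle_{L^2}$, apply $\tau_{-\sigma'}$ to the integrand, so that no derivatives fall on $F^+$. A term of the Taylor expansion then vanishes unless each of the two factors $F^-$ carries at least $N$ derivatives. Hence, for some $c_N>0$,
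\[
	\cE(\widehat A+a_s)-\cE(\widehat A)=-c_Ns^{2N+2}\,T(X)+O(s^{2N+3}),
\]
where
\[
	T(X)=\int\big\langle\hn_X^NF^-,[\iota_X\hn_X^NF^-\wedge\iota_XF^+]\big\rangle
	=(-1)^N\int\big\langle\iota_X\hn_X^NF^-,K(X,\dots,X,\cdot)\big\rangle .
\]
The last equality is checked in an orthonormal frame containing $X$.

Minimality gives $T\leqslant0$. Since $K$ is symmetric and traceless, the average of $T$ over the unit sphere is a multiple of the integral of the full contraction of $K$ with $\hn^NF^-$. This contraction is zero, because $F^-$ is skew. So $T=0$ identically.

Now let $w$ be a compactly supported perturbation, and apply \eqref{eq:min} to $a_s\pm s^{N+3/2}w$. It shows that the first variation of $\cE$ at $\widehat A+a_s$, in the direction $w$, is $O(s^{N+3/2})$. By \eqref{eq:Fs}, this first variation equals
\[
	4\int\langle F^-,[a_s\wedge w]\rangle+O(s^{N+2})
	=\frac{4s^{N+1}}{(N+1)!}\int\langle K(X,\dots,X,\cdot),w\rangle+O(s^{N+2}).
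\]
Thus $K=0$, and \eqref{eq:AN} holds for all $N$.

Let $\fh^\pm$ be generated, at each point, by the components of all $\hn^nF^\pm$. These algebras commute, and by analyticity they form $\hn$-parallel subbundles. Commuting two derivatives only produces brackets of lower order derivatives of $F^\pm$, which gives (b). The center of $\fh^\pm$ is a flat bundle. The component of $F^\pm$ in it is harmonic, so its norm is subharmonic and in $L^2(\rl^3)$, and hence zero. Therefore $\fh^\pm$ is semisimple.

In a radial gauge on $\rl^3$ the algebras $\fh^\pm$ are constant, and $A$ takes values in $\fh^+\oplus\fh^-$. They are parallel along $x_0$, so $\Phi$ normalizes them. Thus $\Phi=\Phi^++\Phi^-+\Phi^0$, with $\Phi^\pm\in\fh^\pm$ and $\Phi^0$ in the centralizer. Now (a) follows from $\nabla\Phi=M^+-M^-$ and $B=M^++M^-$. Finally $C_s=0$, so $\widehat A+a_s$ has the same energy as $\widehat A$. This gives (c).
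\end{proof}

We also need the behavior of monopoles at infinity. For $\SU(2)$ it is due to Jaffe and Taubes \cite{JT80}, and in general to Cherkis and Stern.

\begin{lemma}\label{lem:asymp}
Let $(A,\Psi)$ be a monopole or an antimonopole on a Hermitian vector bundle over $\rl^3$. Then $|\hn^nF|=O(r^{-2})$ for all $n$, and the eigenvalues of $-\ri\Psi$ converge as $r\to\infty$. The largest eigenvalue converges to its supremum over $\rl^3$, and the smallest to its infimum.
\end{lemma}

\begin{proof}
By \cite[Theorem~1.4]{CS25}, a solution of the Bogomolny equation with $L^2$ curvature has $|F|=O(r^{-2})$, and the spectrum of its Higgs field converges at infinity. The derivatives are then bounded by \eqref{eq:reg}.

Take a unit eigenvector $v$ for the largest eigenvalue at a point $y$, and extend it by radial parallel transport. The function $\langle-\ri\Psi v,v\rangle$ touches the largest eigenvalue from below at $y$. Its Laplacian vanishes there, because $\nabla^*\nabla\Psi=0$. So the largest eigenvalue is subharmonic, and the maximum principle applies. The smallest eigenvalue is superharmonic for the same reason.
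\end{proof}

\section{The second variation}\label{sec:second}

In Sections~\ref{sec:second}--\ref{sec:pointwise}, $(A,\Phi)$ is a local minimizer, split as in Proposition~\ref{prop:split}. Elements of $\g$ act on $\g_\cx$ by the adjoint action, which we write as multiplication. We use the real part of the Hermitian inner product, and we set $\Phi_i=\nabla_i\Phi$. The second variation of the energy is
\begin{equation}\label{eq:Q}
	Q(a,\varphi)=\int\sum_i\Big(|\nabla_ja_k-\nabla_ka_j|^2+2\langle B_ia_j,a_k\rangle+|\nabla_i\varphi-\Phi a_i|^2+2\langle\Phi_ia_i,\varphi\rangle\Big).
\end{equation}
It is nonnegative on compactly supported fields with values in $\g_\cx$.

Let $e_0=1,e_1,e_2,e_3$ be the standard basis of the quaternions $\qt$. Tensor products with $\qt$ are taken over $\rl$. The symbols $\Re$, $\Im$ and the bar always refer to $\qt$, and $\sum_q$ is the sum over $q\in\{e_0,\dots,e_3\}$. We will often use
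\begin{equation}\label{eq:quat}
	\sum_q\langle\Re(uq),\Re(vq)\rangle=\langle u,v\rangle,\qquad
	\sum_q\bar q\,u\,q=4\Re u,\qquad
	\sum_qq\,u\,q=-2\bar u .
\end{equation}
Put $S=\sum_ie_i\nabla_i$, and identify $(a,\varphi)$ with $\alpha=\varphi+\sum_ie_ia_i$. Taking the second variation of $\|B+\nabla\Phi\|_{L^2}^2$ gives
\begin{equation}\label{eq:Qquat}
	Q(\alpha)=\int\Big(|\Im(S-\Phi)\alpha|^2+2\sum_i\langle M_i^+\alpha,\alpha e_i\rangle\Big),
	\qquad
	\sum_qQ(\alpha q)=3\|(S-\Phi)\alpha\|_{L^2}^2 .
\end{equation}
Averaging arguments of this kind go back to \cite{BL81,T83}. Below, $\beta_L$ is a cutoff function on $\rl^3$ which equals $1$ for $r\leqslant L$, vanishes for $r\geqslant2L$, and has $|\rd\beta_L|\leqslant C/L$.

\begin{lemma}\label{lem:zero}
Let $\chi\colon\rl^3\to\qt\otimes\g_\cx$ be smooth, with $S\chi=\pm\Phi\chi$ and $(1+r)^{-1}\chi\in L^2$. Then $\fh^\pm$ annihilates $\chi$.
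\end{lemma}

\begin{proof}
Replacing $\Phi$ by $-\Phi$ exchanges $\fh^+$ and $\fh^-$, so we may take the upper sign. Fix $X$, and assume that the components of $\hn_X^lF^+$ annihilate $\chi$ for all $l<n$. By Taylor's theorem and Lemma~\ref{lem:asymp}, we have $\|(a_s)_\mu\chi\|_{L^2}=O(s^{n+1})$.

Let $Q_s\geqslant0$ be the second variation at $\widehat A+a_s$. Since $|\rd\beta_L|\,\chi\to0$ in $L^2$, the second formula in \eqref{eq:Qquat} gives
\[
	\limsup_{L\to\infty}\sum_qQ_s(\beta_L\chi q)=O(s^{2n+2}).
\]
By the Cauchy--Schwarz inequality, the bilinear form of $Q_s$ satisfies $Q_s(\chi q,w)=O(s^{n+1})$ for each compactly supported $w$. The first formula in \eqref{eq:Qquat} now gives
\[
	\int\sum_i\big\langle(\tau_sM_i^+)\chi q,we_i\big\rangle=O(s^{n+1}).
\]
The coefficient of $s^n$ must vanish. So $\sum_i(\hn_X^nM_i^+)\chi\,qe_i\bar q=0$ for each $q$, and hence each of the three terms is zero. The lemma follows by induction on $n$ and Proposition~\ref{prop:split}(b).
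\end{proof}

\section{An auxiliary instanton}\label{sec:instanton}

Decompose $\g_\cx$ orthogonally into irreducible representations of $\fh^+\oplus\fh^-\oplus\rl\Phi^0$. Each summand has the form $E=V\otimes W$, where $V$ and $W$ are irreducible representations of $\fh^+$ and $\fh^-$, and $\Phi^0$ acts by a scalar. We call $E$ \emph{mixed} if both $V$ and $W$ are nontrivial. In this section and the next we fix a mixed summand, and all fields take values in $E$ or $\qt\otimes E$.

Put $\Psi=\Phi^+-\Phi^-$. Then $(A,\Psi)$ is a monopole, and
\begin{equation}\label{eq:Psi}
	B=\nabla\Psi,\qquad[\Psi,\Phi]=0,\qquad\sum_{l=1}^3\nabla_lF_{li}=[\Psi,\nabla_i\Psi]=[\Phi,\Phi_i].
\end{equation}
We extend $\nabla$ to $\rl^4$ by setting $\nabla_0=\partial_0-\Psi$. This is not the connection $\hn$. It is an instanton, since $[\nabla_0,\nabla_i]=[\nabla_j,\nabla_k]=B_i$, and it has $\Phi_0\coloneqq\nabla_0\Phi=0$. Define
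\[
	D=\sum_\mu e_\mu\nabla_\mu=\nabla_0+S,\qquad
	\Db=\sum_\mu\bar e_\mu\nabla_\mu=\nabla_0-S,\qquad
	\Delta=-\sum_\mu\nabla_\mu^2,\qquad
	\Gamma=\sum_ie_i\Phi_i .
\]
Then $D^*=-\Db$, the endomorphism $\Gamma$ is symmetric, and
\begin{equation}\label{eq:weitz}
	\Db D=-\Delta,\qquad D\Db=-\Delta-2\sum_ie_iB_i,\qquad[D,\Phi]=\Gamma=-[\Db,\Phi].
\end{equation}
By Lemma~\ref{lem:asymp}, we have $|B|+|\Gamma|\leqslant C(1+r)^{-2}$.

Let $R$ be the 2-form with $R_{jk}=R_{i0}=B_i$. For $a=\sum_\mu e_\mu a_\mu$ and an $E$-valued function $\varphi$, set
\begin{equation}\label{eq:h}
	h(a,\varphi)=|D\varphi-\Phi a|^2+2\sum_\mu\langle\Phi_\mu a_\mu,\varphi\rangle+\frac12\sum_{\mu,\nu}\langle R_{\mu\nu}a_\mu,a_\nu\rangle .
\end{equation}
The last term equals $\frac12\sum_i\langle B_ia,ae_i\rangle$. On zero modes, $h$ is modeled on the Hessian of the potential on monopole moduli spaces studied by Tong \cite{To99}, but we will not use this interpretation.

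Write $f_{\mu\nu}=\nabla_\mu a_\nu-\nabla_\nu a_\mu$ and $b=\sum_ie_if_{jk}$, so that $\Im\Db a=\sum_ie_i(f_{0i}-f_{jk})$. For compactly supported fields on $\rl^4$, integration by parts gives
\begin{equation}\label{eq:top}
	\int\big(|b|^2+\langle b,\Im\Db a\rangle\big)=\int\sum_i\langle f_{0i},f_{jk}\rangle
	=-\int\sum_i\big(\langle B_ia_j,a_k\rangle+\langle B_ia_0,a_i\rangle\big).
\end{equation}
Comparing \eqref{eq:h} with \eqref{eq:Q}, and using \eqref{eq:top}, we get
\begin{equation}\label{eq:hQ}
	\int_{\rl^4}h(a,\varphi)=\int_\rl Q(\Im a,\varphi)\,\rd x_0+\int_{\rl^4}\Big(|\nabla_0\varphi-\Phi a_0|^2+\langle b,\Im\Db a\rangle\Big).
\end{equation}

\begin{lemma}\label{lem:positive}
If $a\in L^2(\rl^4)$ satisfies $\Im\Db a=0$ weakly, and $\varphi\in C_c^\infty(\rl^4)$, then $\int h(a,\varphi)\geqslant0$.
\end{lemma}

\begin{proof}
By cutting off and mollifying, we find $a^n\in C_c^\infty$ with $a^n\to a$ and $\Im\Db a^n\to0$ in $L^2$. By \eqref{eq:top}, the corresponding $b^n$ are bounded in $L^2$. Now pass to the limit in \eqref{eq:hQ} and use $Q\geqslant0$.
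\end{proof}

Our test fields will be approximate solutions of the equation $\DD(\psi,\omega)=0$, where $\psi$ and $\omega$ take values in $\qt\otimes E$ and
\[
	\DD(\psi,\omega)=(D\omega-2\Phi\psi,\ \Db\psi).
\]
This operator is formally skew-adjoint. For $c\in\rl$, let $\DD_c$ be the operator on $\rl^3$ obtained by replacing $\partial_0$ by $\ri c$. The following Liouville theorem is where we use that $E$ is mixed.

\begin{lemma}\label{lem:liouville}
If $\DD_c(\psi,\omega)=0$ and $(1+r)^{-1}(\psi,\omega)\in L^2(\rl^3)$, then $\psi=\omega=0$.
\end{lemma}

\begin{proof}
In this proof $\nabla_0=\ri c-\Psi$, and integrals are over $\rl^3$. Formula \eqref{eq:hQ} holds in this setting too, without the integration in $x_0$. For any compactly supported $(\psi,\omega)$, apply it to $a_q=\psi q$ and $\varphi_q=\Re(\omega q)$. By \eqref{eq:quat},
\begin{align*}
	\sum_qh(a_q,\varphi_q)&=\sum_\mu|\nabla_\mu\omega|^2-2\langle D\omega,\Phi\psi\rangle+4|\Phi\psi|^2-2\langle\Gamma\psi,\omega\rangle,\\
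	\sum_q\langle b_q,\Im\Db a_q\rangle&=2\langle S\psi,\Db\psi\rangle .
\end{align*}
We integrate by parts, using \eqref{eq:weitz}. The nonnegative form $\mathcal Q(\psi,\omega)=\sum_qQ(\Im a_q,\varphi_q)$ is then given by
\begin{equation}\label{eq:average}
	\mathcal Q(\psi,\omega)=\int\Big(|D\omega-2\Phi\psi|^2-|\nabla_0\omega-\Phi\psi|^2+2\langle\Db\psi,\Phi\omega-S\psi\rangle\Big).
\end{equation}

Now let $\zeta=(\psi,\omega)$ be as in the statement. By \eqref{eq:weitz}, we have $|\Delta\zeta|\leqslant C(1+r)^{-2}|\zeta|$. Pairing $\Delta\zeta$ with $\beta_L^2\zeta$ shows that $\nabla_\mu\zeta\in L^2$ for all $\mu$. Hence also $2\Phi\psi=D\omega\in L^2$. Insert $\beta_L\zeta$ in \eqref{eq:average}, and in the last term move $\Phi$ onto $\psi$. Since $|\rd\beta_L|\,\zeta\to0$ in $L^2$, we obtain
\[
	0\leqslant\lim_{L\to\infty}\mathcal Q(\beta_L\zeta)=-\|\nabla_0\omega-\Phi\psi\|_{L^2}^2 .
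\]
So $\nabla_0\omega=\Phi\psi$, and therefore $S\omega=\Phi\psi$.

The limit above is zero. By the Cauchy--Schwarz inequality, $\zeta$ is $\mathcal Q$-orthogonal to every compactly supported pair $(\psi',0)$. By \eqref{eq:average}, this says that $v=\Phi\omega-S\psi$ satisfies $Dv=0$. Then $\Delta v=0$, so $|v|^2$ is subharmonic. As $(1+r)^{-1}v\in L^2$, the mean value inequality gives $v=0$.

We have shown that $S(\psi\pm\omega)=\pm\Phi(\psi\pm\omega)$. By Lemma~\ref{lem:zero}, $\fh^\pm$ annihilates $\psi\pm\omega$. Since $E$ is mixed, both fields vanish.
\end{proof}

By Kato's inequality and exhaustion by balls, $\Delta$ has a symmetric Green's operator $\Delta^{-1}$ on $\rl^4$, whose kernel is bounded by $(4\pi^2|x-x'|^2)^{-1}$. Decaying solutions of $\Delta\chi=f$ are unique, so $\Delta^{-1}$ commutes with translations in $x_0$. The use of this operator, and of the Fourier transform in $x_0$, is familiar from the ADHM--Nahm construction; see \cite{CG84}.

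\begin{lemma}\label{lem:dense}
The fields
\[
	D\omega_0-2\Phi\psi_0+2\Gamma\Delta^{-1}\Db\psi_0,\qquad\psi_0,\omega_0\in C_c^\infty(\rl^4;\qt\otimes E),
\]
form a dense subspace of $L^2(\rl^4,|x|^2\rd x)$.
\end{lemma}

\begin{proof}
The decay of $\Gamma$ gives $|x|^{-1}\Gamma\in L^2(\rl^4)$, so these fields do lie in the weighted space. Let $\psi$ satisfy $|x|^{-1}\psi\in L^2(\rl^4)$, and suppose that its unweighted $L^2$ pairing with each of them is zero. We must show that $\psi=0$.

The function $(1+|x|)^{-2}|\Gamma\psi|$ is integrable. Hence $\omega=2\Delta^{-1}\Gamma\psi$ is defined, and $(1+|x|)^{-5}\omega$ is integrable. Varying $\omega_0$ gives $\Db\psi=0$, and varying $\psi_0$ gives $D\omega=2\Phi\psi$. So $\DD(\psi,\omega)=0$, and both fields are smooth.

Let $Z\subset\rl$ be the finite set of limits of the eigenvalues of $-\ri\Psi$ on $E$. If $c\notin Z$, then $\ri c-\Psi$ is uniformly invertible outside a compact set. As in \cite{C78}, we apply \eqref{eq:weitz}, first to the first component and then to the second, and get
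\[
	\|\zeta\|_{L^2_1}\leqslant C\big(\|\DD_c\zeta\|_{L^2}+\|\zeta\|_{L^2(\{r\leqslant C\})}\big).
\]
Thus the skew-adjoint operator $\DD_c$ is Fredholm. By Lemma~\ref{lem:liouville} it is invertible. It remains invertible after conjugation by $\exp(\varepsilon\sqrt{1+r^2})$ for small $\varepsilon$, locally uniformly in $c$. So for $f\in C_c^\infty(\rl^3)$, the field $\DD_c^{-1}f$ and all its derivatives in $c$ and $y$ decay exponentially.

For $\kappa\in C_c^\infty(\rl\setminus Z)$, it follows that $w=\int\kappa(c)e^{\ri cx_0}\DD_c^{-1}f\,\rd c$ decays rapidly on $\rl^4$. Hence $(\psi,\omega)$ is orthogonal to $\DD w=f\int\kappa(c)e^{\ri cx_0}\rd c$. This shows that the Fourier transform of $\psi$ in $x_0$ is supported in $Z$. So the pairing of $\psi(x_0,\cdot)$ with any test function on $\rl^3$ is a sum of exponentials with polynomial coefficients. This pairing lies in $L^2((1+x_0^2)^{-1}\rd x_0)$, so the coefficients are constant. Therefore
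\[
	\psi=\sum_{c\in Z}e^{\ri cx_0}\psi_c(y).
\]
Integrating $|x|^{-2}|\psi|^2$ over $|x_0|\leqslant1$ shows that $(1+r)^{-1}\psi_c\in L^2(\rl^3)$.

By translation invariance, $\omega=\sum_ce^{\ri cx_0}\omega_c$, and $|\omega_c|$ is bounded by a multiple of the Newtonian potential of $|\Gamma\psi_c|$ on $\rl^3$. Since $(1+r)\Gamma\psi_c\in L^2$, Hardy's inequality and its dual give $r^{-1}\omega_c\in L^2$. Now $\DD_c(\psi_c,\omega_c)=0$, and Lemma~\ref{lem:liouville} gives $\psi_c=0$.
\end{proof}

\section{A pointwise inequality}\label{sec:pointwise}

We identify $x\in\rl^4$ with $\sum_\mu x_\mu e_\mu\in\qt$. A harmonic spinor $\psi$ gives solutions $\psi qx$ of the linearized instanton equation; see \cite{JR77}. We apply this to a spinor with a pole. The resulting singularity is pure gauge, and removing it leaves a local term at the pole. At infinity we control the fields by means of a subharmonic function and the Green's function, as is done for the Higgs field in \cite[Theorem~IV.10.3]{JT80} and \cite{NO21}.

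\begin{proposition}\label{prop:pointwise}
Let $E$ be a mixed summand. At every point of $\rl^3$, and for every $v\in\qt\otimes E$,
\begin{equation}\label{eq:pointwise}
	|\Phi v|^2+\frac12\sum_i\langle B_iv,ve_i\rangle\geqslant0 .
\end{equation}
\end{proposition}

\begin{proof}
After a translation, the point is the origin. Put $\eta=\bar v$.

\smallskip
\emph{Step 1: The test fields.} For $\psi_0,\omega_0\in C_c^\infty(\rl^4;\qt\otimes E)$, define
\[
	\chi=\Delta^{-1}\big(4\pi^2\delta_0\eta+\Db\psi_0\big),\qquad\psi=\psi_0+D\chi,\qquad\omega=\omega_0+2\Phi\chi .
\]
Away from the origin we have $\Db\psi=0$, and
\begin{equation}\label{eq:u}
	u\coloneqq D\omega-2\Phi\psi=D\omega_0-2\Phi\psi_0+2\Gamma\chi .
\end{equation}
The field $\widehat\chi=|x|^2\chi$ is bounded, so $u\in L^2(|x|^2\rd x)$. We claim that
\begin{equation}\label{eq:chi}
	\widehat\chi(0)=\eta,\qquad\nabla\widehat\chi=O(|x|)\ \text{ as }x\to0,\qquad|x|^{-1}\nabla\widehat\chi\in L^2(\rl^4),
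\end{equation}
where $\nabla$ includes all four derivatives.

In a radial gauge on $\rl^4$ the connection form is $O(|x|)$. Its divergence is $O(|x|^2)$, by the Yang--Mills equation. So $\Delta(\chi-|x|^{-2}\eta)$ is bounded near the origin, and $\chi-|x|^{-2}\eta$ is $C^1$ there. This proves the first two claims. Outside a compact set $\Delta\chi=0$, and hence
\[
	\sum_\mu\partial_\mu^2\big(|x|^2|\chi|^2\big)=2|x|^{-2}|\nabla\widehat\chi|^2 .
\]
Thus $|x|^2|\chi|^2$ is subharmonic there, and it is $O(|x|^{-2})$. Integrating against rescaled cutoff functions shows that its Laplacian has finite mass. This is the third claim.

For $q\in\{e_0,\dots,e_3\}$, set
\begin{gather*}
	a_q=\psi qx,\qquad\varphi_q=\Re(\omega qx),\qquad\xi_q=2\Re(\chi qx),\\
	a_q'=a_q-D\xi_q,\qquad\varphi_q'=\varphi_q-\Phi\xi_q .
\end{gather*}
By \eqref{eq:quat}, we have $\Db a_q=4\Re(\psi q)$. Together with \eqref{eq:weitz}, this gives $\Im\Db a_q=\Im\Db a_q'=0$ away from the origin. For a constant $\zeta\in\qt$,
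\[
	\sum_\mu e_\mu\partial_\mu\big(2|x|^{-2}\Re(\zeta x)\big)=-2|x|^{-4}x\zeta x=\Big(\sum_\mu e_\mu\partial_\mu|x|^{-2}\Big)\zeta x .
\]
So the terms of $a_q'$ in which $\widehat\chi$ is not differentiated cancel, and
\[
	|a_q'|\leqslant|x||\psi_0|+C|x|^{-1}|\nabla\widehat\chi| .
\]
By \eqref{eq:chi}, $a'_q$ is in $L^2(\rl^4)$ and is bounded near the origin. Hence $\Im\Db a_q'=0$ weakly on all of $\rl^4$. Moreover, $\varphi_q'=\Re(\omega_0qx)$ is smooth and compactly supported. Lemma~\ref{lem:positive} gives
\begin{equation}\label{eq:hpos}
	\int_{\rl^4}\sum_qh(a_q',\varphi_q')\geqslant0 .
\end{equation}

\smallskip
\emph{Step 2: Two divergence identities.} We work away from the origin. We have $\varphi_q=\Re(x\omega q)$ and $(a_q)_\mu=\Re(x\bar e_\mu\psi q)$. The last term of \eqref{eq:h} sums to zero over $q$, because $\sum_qq(xe_i\bar x)\bar q=0$. By \eqref{eq:quat}, the other terms give
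\[
	\sum_qh(a_q,\varphi_q)=|\nabla(x\omega)|^2+4\langle x\omega,\Phi\psi\rangle
	+|x|^2\big(4|\Phi\psi|^2-2\langle D\omega,\Phi\psi\rangle-2\langle\Gamma\psi,\omega\rangle\big).
\]
We substitute
\[
	|\nabla(x\omega)|^2=\frac12\sum_\mu\partial_\mu^2|x\omega|^2-2\langle x\omega,D\omega\rangle+|x|^2\langle\omega,\Delta\omega\rangle
\]
and use $\Db u=-\Delta\omega+2\Gamma\psi$. The result is
\begin{equation}\label{eq:div1}
	\sum_qh(a_q,\varphi_q)=|x|^2|u|^2+\frac12\sum_\mu\partial_\mu^2|x\omega|^2-\sum_\mu\partial_\mu\big(|x|^2\langle e_\mu\omega,u\rangle\big).
\end{equation}

Next, the symmetric bilinear form of $h$, evaluated on pairs $(a,\varphi)$ and $(D\xi,\Phi\xi)$, is
\begin{multline*}
	\sum_\mu\partial_\mu\Big(\langle\Phi_\mu\xi,\varphi\rangle+\frac12\sum_\nu\langle R_{\mu\nu}\xi,a_\nu\rangle\Big)
	-\sum_\mu\langle(\nabla_\mu\Phi_\mu)\xi,\varphi\rangle\\
	+\sum_\nu\Big\langle\Big([\Phi,\Phi_\nu]-\frac12\sum_\mu\nabla_\mu R_{\mu\nu}\Big)\xi,a_\nu\Big\rangle
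	+\frac12\sum_i\langle B_i\xi,f_{0i}-f_{jk}\rangle .
\end{multline*}
The second term vanishes because $\nabla^*\nabla\Phi=0$. The third vanishes by \eqref{eq:Psi} and the Bianchi identity, since $\nabla_0R_{0i}=[\Psi,\nabla_i\Psi]$. The fourth vanishes if $\Im\Db a=0$. We apply this to $(a_q+a_q',\varphi_q+\varphi_q')$ and $\xi_q$, which computes $h(a_q,\varphi_q)-h(a_q',\varphi_q')$. Together with \eqref{eq:div1}, it yields
\begin{equation}\label{eq:div2}
	\sum_qh(a_q',\varphi_q')=|x|^2|u|^2+\frac12\sum_\mu\partial_\mu^2|x\omega|^2-\sum_\mu\partial_\mu Y_\mu,
\end{equation}
where
\[
	Y_\mu=|x|^2\langle e_\mu\omega,u\rangle+\sum_q\Big(\langle\Phi_\mu\xi_q,\varphi_q+\varphi_q'\rangle+\frac12\sum_\nu\big\langle R_{\mu\nu}\xi_q,(a_q+a_q')_\nu\big\rangle\Big).
\]

\smallskip
\emph{Step 3: Integration.} We multiply \eqref{eq:div2} by the superharmonic function $\vartheta_L=(1+|x|^2/L^2)^{-1}$, integrate over $|x|>\varepsilon$, and move the derivatives onto $\vartheta_L$.

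Near the origin, \eqref{eq:chi} gives
\begin{align*}
	-\tfrac12\partial_{|x|}|x\omega|^2&=4|\Phi\eta|^2|x|^{-3}+O(|x|^{-2}),\\
	\sum_\mu\frac{x_\mu}{|x|}Y_\mu
	&=\frac12\sum_{q,\mu,\nu}\frac{x_\mu}{|x|}\langle R_{\mu\nu}\xi_q,\nabla_\nu\xi_q\rangle+O(|x|^{-2})
	=\frac2{|x|^5}\sum_{\mu,\nu}x_\mu\langle R_{\mu\nu}x\eta,e_\nu\eta\rangle+O(|x|^{-2}).
\end{align*}
In the last step the radial part of $\nabla\xi_q$ drops out, because $R$ is skew. So, as $\varepsilon\to0$, the boundary terms at $|x|=\varepsilon$ converge to
\begin{align*}
	8\pi^2|\Phi\eta|^2+\pi^2\sum_{\mu,\nu}\langle R_{\mu\nu}e_\mu\eta,e_\nu\eta\rangle
	&=8\pi^2|\Phi\eta|^2-4\pi^2\sum_i\langle B_i\eta,e_i\eta\rangle\\
	&=8\pi^2\Big(|\Phi v|^2+\frac12\sum_i\langle B_iv,ve_i\rangle\Big),
\end{align*}
with $\Phi$ and $B$ evaluated at the origin.

For large $|x|$ we have
\[
	|x\omega|^2\leqslant C|x|^{-2},\qquad|Y|\leqslant C(1+r)^{-2}|x|^{-2}\big(1+|\nabla\widehat\chi|\big).
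\]
By \eqref{eq:chi}, the function $|x|^{-1}|Y|$ is integrable at infinity. Using one more cutoff, we see that for fixed $L$ there are no boundary terms at infinity. The term $\frac12\int|x\omega|^2\sum_\mu\partial_\mu^2\vartheta_L$ is nonpositive. The term $\int\langle Y,\rd\vartheta_L\rangle$ tends to zero as $L\to\infty$, by dominated convergence. With \eqref{eq:hpos}, we conclude that
\[
	0\leqslant\int_{\rl^4}|x|^2|u|^2+8\pi^2\Big(|\Phi v|^2+\frac12\sum_i\langle B_iv,ve_i\rangle\Big).
\]
By \eqref{eq:u} and Lemma~\ref{lem:dense}, we can choose $\psi_0$ and $\omega_0$ so that the first term is arbitrarily small.
\end{proof}

The inequality \eqref{eq:pointwise} forces the Higgs field to have a sign on $E$.

\begin{proposition}\label{prop:sign}
Let $E$ be a mixed summand. Then the Hermitian endomorphisms
\[
	-\ri\big(\Phi^0+\Phi^+(y)+\Phi^-(y')\big),\qquad y,y'\in\rl^3,
\]
of $E$ are either all positive semidefinite or all negative semidefinite.
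\end{proposition}

\begin{proof}
Let $H=-\ri\Phi|_E$ and $g=\arctan(H/\delta)$, for $\delta>0$. Then $g$ is bounded and Hermitian, it commutes with $\Phi$ and $\Psi$, and $\nabla g=O(r^{-2})$. Apply \eqref{eq:pointwise} to $v=\sum_ie_i(\nabla_ig)w$, and sum over $w$ in a unitary basis of $E$. In terms of the Hilbert--Schmidt product,
\begin{equation}\label{eq:trace}
	0\leqslant\int_{\rl^3}\Big(|\Phi\nabla g|^2+\frac14\sum_{l,n=1}^3\langle[F_{ln},\nabla_lg],\nabla_ng\rangle\Big).
\end{equation}
After an integration by parts, the second term becomes
\[
	-\frac14\int\Big(\sum_{l,n=1}^3\langle[\nabla_lF_{ln},g],\nabla_ng\rangle+|[B,g]|^2\Big).
\]
We have $[\nabla\Phi,g]=-[\Phi,\nabla g]$ and $[\nabla\Psi,g]=-[\Psi,\nabla g]$. By \eqref{eq:Psi}, the first summand therefore equals $|[\Phi,\nabla g]|^2$, and it also equals $|[\Psi,\nabla g]|^2=|[B,g]|^2$. In a unitary eigenbasis of $H$, with eigenvalues $\lambda_l$, inequality \eqref{eq:trace} now reads
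\[
	0\leqslant\int\Big(|\Phi\nabla g|^2-\frac12|[\Phi,\nabla g]|^2\Big)
	=\int\sum_{l,n}\lambda_l\lambda_n\left(\frac{\arctan(\lambda_l/\delta)-\arctan(\lambda_n/\delta)}{\lambda_l-\lambda_n}\right)^2|(\nabla H)_{ln}|^2 .
\]
The quotient is read as a derivative when $\lambda_l=\lambda_n$.

If $\lambda_l\lambda_n\geqslant0$, the coefficient is at most $\lambda_l\lambda_n\delta^2(\delta^2+\lambda_l\lambda_n)^{-2}$. This is bounded by $\frac14$ and tends to zero with $\delta$. If $\lambda_l\lambda_n<0$, the coefficient is negative and has a negative limit. Since $\nabla H\in L^2$, dominated convergence and Fatou's lemma show that, almost everywhere,
\begin{equation}\label{eq:offdiag}
	(\nabla H)_{ln}=0\quad\text{whenever }\lambda_l\lambda_n<0 .
\end{equation}

The kernel of $H$ at a point is spanned by vectors $v=v^+\otimes v^-\in V\otimes W$, where $v^\pm$ is an eigenvector of $\Phi^\pm$. The nonnegative form \eqref{eq:pointwise} vanishes at $e_0v$, so $e_0v$ lies in its null space. This means that $B_iv=0$ for all $i$, that is,
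\[
	(\nabla_i\Phi^+)v^+\otimes v^-=v^+\otimes(\nabla_i\Phi^-)v^- .
\]
Both sides must then be multiples of $v$. Hence $\nabla H$ preserves $\ker H$.

The signature of $H$ is locally constant on a dense open set. By \eqref{eq:offdiag} and the last paragraph, $\nabla H$ preserves the positive, negative and null subspaces of $H$ there. So the three spectral projections are $\nabla$-parallel. They commute with $\Phi$, so they are $\hn$-parallel, and they commute with all $\hn^nF^\pm$. By Proposition~\ref{prop:split}(b) and Schur's lemma, each is $0$ or $1$. By continuity, the product of the largest and the smallest eigenvalue of $H$ is nonnegative everywhere.

On $V\otimes W$, the extreme eigenvalues of $H$ are the sums of those of $-\ri\Phi^0$, $-\ri\Phi^+$ and $-\ri\Phi^-$. By Lemma~\ref{lem:asymp}, their limits at infinity are the supremum and the infimum of all eigenvalues of the endomorphisms in the statement. The product of these two limits is nonnegative, which proves the claim.
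\end{proof}

\section{The proofs of Main Theorem~\ref{thm:main} and Corollary~\ref{cor:rank}}\label{sec:proofs}

\begin{proof}[Proof of Main Theorem~\ref{thm:main}]
Clearly (2) implies (1).

\smallskip
\emph{(1) implies (3).} Split $(A,\Phi)$ as in Proposition~\ref{prop:split}, and choose Cartan subalgebras $\ft^\pm\subset\fh^\pm$. After a constant gauge transformation, $\ft$ contains $\ft^+$, $\ft^-$ and $\Phi^0$, and $\Phi^0$ is dominant.

Let $C^\pm\subset\ft^\pm$ be the closed convex hull of the elements which are conjugate to a value of $\Phi^\pm$ under the group generated by $\fh^\pm$. This set is compact and invariant under the Weyl group of $\fh^\pm$. By Proposition~\ref{prop:split}(b), no component of $\Phi^\pm$ in a simple ideal vanishes identically. The Weyl group of each ideal acts irreducibly, so $C^\pm$ is a neighborhood of $0$ in $\ft^\pm$. Put $C=\Phi^0+C^++C^-$.

Suppose that a root is nonzero on both $\ft^+$ and $\ft^-$. Then its restriction to $\ft^+\oplus\ft^-\oplus\rl\Phi^0$ is a weight of a mixed summand. By Proposition~\ref{prop:sign}, it does not take both signs on $C$. So the roots which take both signs on $C$ fall into two classes: the set $\Sigma^+$ of those which vanish on $\ft^-$, and the set $\Sigma^-$ of those which vanish on $\ft^+$.

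Let $\alpha\in\Sigma^+$ and $\beta\in\Sigma^-$. Then $\alpha+\beta$ and $\alpha-\beta$ take both signs on $C$, and they are nonzero on both $\ft^+$ and $\ft^-$. Hence they are not roots, and $\alpha$ is orthogonal to $\beta$.

For $t\in\ft$, let $I(t)$ be the set of positive roots which are negative at $t$. The span of $I(t)$ is spanned by simple roots. Indeed, if $I(t)$ is nonempty, then it contains a simple root $\gamma$, and $I(t)=\{\gamma\}\sqcup s_\gamma I(s_\gamma t)$, where $s_\gamma$ is the reflection in $\gamma$. So its span is that of $\gamma$ and $I(s_\gamma t)$, and we conclude by induction on its size.

Since $\Phi^0$ is dominant and lies in the relative interior of $C$, the set of positive roots in $\Sigma^\pm$ is the union of the sets $I(\Phi^0+t)$, for $t\in C^\pm$. Therefore the span of $\Sigma^\pm$ is the span of a set $J^\pm$ of simple roots, and $J^+$ is orthogonal to $J^-$. Let $\fl^\pm$, $\fz$ and $\fn$ be the associated algebras.

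A root vector of $\fh^\pm_\cx$ is a sum of root vectors of $\g_\cx$ whose roots vanish on $\ft^\mp$ and at $\Phi^0$, but not on $\ft^\pm$. These roots belong to $\Sigma^\pm$, so $\fh^\pm\subset\fl^\pm$. Write $\Phi^0=t^++t^-+z$, with $t^\pm\in\ft\cap\fl^\pm$ and $z\in\fz$. Then $t^\pm$ commutes with $\fh^\pm$. Thus $(A^+,\Phi^++t^+)$ is an $\fl^+$-valued monopole, and $(A^-,\Phi^-+t^-)$ is an $\fl^-$-valued antimonopole.

Finally, the roots of $\fn$ are positive and do not take both signs on $C$. They are nonnegative at the relative interior point $\Phi^0$, and hence on all of $C$. Each value of $\Phi$ is conjugate to a point of $C$ by an element which preserves $\fn$. So $(A,\Phi)$ is separated.

\smallskip
\emph{(3) implies (2).} We now use the notation of Definition~\ref{def:sep}. For a simple root $\gamma\notin J^+\cup J^-$, let $\fn_\gamma\subset\fn$ be the sum of the root spaces whose roots agree with $\gamma$ on $\fz$. This is an irreducible representation of $\fl^+\oplus\fl^-$ by \cite{K10}, and hence a tensor product. Let $m_\gamma^\pm$ be the infimum over $\rl^3$ of the smallest eigenvalue of $-\ri\ad\Phi^\pm$ on $\fn_\gamma$. We let $r\to\infty$ in the positivity condition and use Lemma~\ref{lem:asymp}. This gives
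\[
	m_\gamma^++m_\gamma^-+\gamma(z)\geqslant0 .
\]
These simple roots are linearly independent on $\fz$. So we can write $z=z^++z^-$, with $z^\pm\in\fz$ and $m_\gamma^\pm+\gamma(z^\pm)\geqslant0$ for all of them. Put $\Xi^\pm=\Phi^\pm+z^\pm$.

By this choice, each value of $\Xi^\pm$ is conjugate to a dominant element of $z^\pm+(\ft\cap\fl^\pm)$. For dominant $t$ and $t'$, we have $\langle\Ad_gt,t'\rangle\leqslant\langle t,t'\rangle$ for all $g\in\rG$, by Kostant's convexity theorem \cite{K73}. The spaces $\fl^+$, $\fl^-$ and $\fz$ are mutually orthogonal. Hence
\begin{equation}\label{eq:kostant}
	\langle\Ad_g\Xi^+(y'),\Xi^-(y)\rangle\leqslant\langle z^+,z^-\rangle=\langle\Xi^+(y),\Xi^-(y)\rangle
\end{equation}
for all $g\in\rG$ and $y,y'\in\rl^3$.

Let $\mathcal K\subset\g$ be the closed convex hull of the adjoint orbits of the values of $\Xi^+$, and let $\pi\colon\g\to\mathcal K$ be the nearest point projection. Since $\Phi=\Xi^++\Xi^-$, inequality \eqref{eq:kostant} says that $\pi(\Phi)=\Xi^+$. The reflection $\Theta=2\pi-\mathrm{id}$ is $\rG$-equivariant and $1$-Lipschitz. It satisfies $\Theta(\Phi)=\Xi^+-\Xi^-$, and so
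\begin{equation}\label{eq:folded}
	\nabla\big(\Theta(\Phi)\big)=B,\qquad|\nabla\Phi|=|B| .
\end{equation}

Let $(A',\Phi')$ agree with $(A,\Phi)$ outside a compact set. Trivializing by parallel transport along coordinate lines shows that $|\nabla'(\Theta(\Phi'))|\leqslant|\nabla'\Phi'|$ almost everywhere. By the Bianchi identity, $\langle B',\nabla'(\Theta(\Phi'))\rangle$ is the divergence of the locally Lipschitz vector field $\langle B',\Theta(\Phi')\rangle$. Stokes' theorem and \eqref{eq:folded} now give
\[
	\cE(A',\Phi')\geqslant2\int\big\langle B',\nabla'(\Theta(\Phi'))\big\rangle=2\int\big\langle B,\nabla(\Theta(\Phi))\big\rangle=\cE(A,\Phi).\qedhere
\]
\end{proof}

\begin{remark}
The last argument does not need $(A',\Phi')$ to agree with $(A,\Phi)$ near infinity. It applies to every configuration for which the flux of $\langle B',\Theta(\Phi')\rangle$ through large spheres has the same limit as it has for $(A,\Phi)$.
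\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
If $\rG$ is simple of rank at most two, then no two simple roots are orthogonal. So $J^+$ or $J^-$ is empty, and every separated configuration is a monopole or an antimonopole.

If the rank is at least three, then the Dynkin diagram is a tree with at least three vertices, so there are two orthogonal simple roots $\gamma^\pm$. Take $J^\pm=\{\gamma^\pm\}$. Place the Prasad--Sommerfield monopole \cite{PS75} in $\fl^+\cong\mathfrak{su}(2)$, and the corresponding antimonopole in $\fl^-$. Their Higgs fields are bounded. Hence the sum is separated as soon as all other simple roots are large enough at $z\in\fz$. By Main Theorem~\ref{thm:main} it is a global minimizer, and it solves neither Bogomolny equation.
\end{proof}

\end{document}
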